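\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Global well-posedness for the energy-critical NLS on $\Sp^2\times\Sp^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing cubic Schr\"odinger equation is globally well-posed for arbitrary data of finite energy on $\Sp^2\times\Sp^2$ and on $\Sp^2\times\T^2$, where it is energy-critical. The proof rests on two new scale-invariant estimates: a refined $L^4$ Strichartz inequality, which comes from a quantitative form of the extinction argument used on $\Sp^3$, and a bilinear inequality, which comes from a transference to the flat torus.
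\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the Cauchy problem for
\begin{equation}\label{NLS}
(i\partial_t+\Delta)u=|u|^2u
\end{equation}
on the product $M=\Sp^2\times\Sp^2$ of two unit spheres. Since $M$ has dimension four, the equation is energy-critical.

\medskip

Our aim is to bring the ideas developed by Pausader, Tzvetkov and Wang \cite{PTW} for the quintic equation on $\Sp^3$ to a curved closed manifold of dimension four. On $\Sp^3$, a critical local theory was available from the start. Here it is not, and we use their treatment of the linear flow to construct one, in a form precise enough to handle large data.

\medskip

The theory on compact manifolds goes back to Bourgain \cite{Bo2} and to Burq, G\'erard and Tzvetkov \cite{BGT1,BGT2}. In dimension three, the energy-critical problem was solved for small data on $\T^3$, on Zoll manifolds and on $\Sp^1\times\Sp^2$ in \cite{HTT,He,HS}, and for large data on $\T^3$ and $\Sp^3$ in \cite{IP2,PTW}. In dimension four, the Euclidean theorem is due to Ryckman and Visan \cite{RV}. Flat cylinders and tori are also understood, see \cite{HTT2,Bo3,KV} for small data and \cite{IP1,Yue,Kw} for large data. Recent work on related energy-critical problems includes \cite{CW,ZZZ}.

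Much less is known on curved closed four-manifolds. The general theory of \cite{BGT1} gives local well-posedness of \eqref{NLS} in $H^s$ for $s>3/2$, and on $\Sp^4$ the scale-invariant $L^4$ Strichartz estimate is false. G\'erard and Pierfelice \cite{GP} reached the energy space for weaker nonlinearities. Zhang \cite{Zh} obtained critical and almost critical local results on many products of spheres and tori. Deng, Zhang and Zhao \cite{DZZ} solved \eqref{NLS} for small data in $H^1$ on the noncompact manifold $\R\times\Sp^3$. We know of no well-posedness result for \eqref{NLS} in $H^1$ on a non-flat closed four-manifold, even for small data and short times. We prove the following.

\begin{theorem}\label{Main}
Every $u_0\in H^1(\Sp^2\times\Sp^2)$ is the initial value of a unique global strong solution $u$ of \eqref{NLS}. For every compact interval $I$, the map $u_0\mapsto u$ from $H^1$ to $C(I:H^1)$ is smooth, and Lipschitz on bounded sets. If $u_0\in H^m$ for an integer $m\ge1$, then $u\in C(\R:H^m)$.
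\end{theorem}

Strong solutions are defined in Section \ref{SecNot}. By uniqueness, the theorem descends to Riemannian quotients of $M$, such as the Grassmannian of planes in $\R^4$.

\medskip

On spheres, one usually estimates the oscillations in time first and then applies $L^p$ bounds for eigenfunctions. In $L^4$ this loses $1/8$ of a derivative for each factor $\Sp^2$, because of the harmonics which concentrate on great circles. Two ingredients allow us to avoid this loss.

The first comes from the extinction lemma \cite[Lemma 4.4]{PTW}. There, the evolution of a concentrated wave is controlled far from its center by the decay of the zonal functions, and near its center by a Weyl sum. The same paper exploits the fact that a cutoff to a ball of radius $1/A$ has size $1/A$ between two eigenspaces \cite[Lemmas 2.3 and 5.3]{PTW}. We combine these three facts at every distance from the diagonal, inside Bourgain's level set argument \cite{Bo1,Bo2}. The outcome is Corollary \ref{Stric}: the scale-invariant $L^4$ estimate holds on $M$, and on short time intervals only waves which concentrate at a point can saturate it.

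The second concerns the interaction of two waves of very different frequencies. The Clebsch--Gordan formula shows that the component of degree $\ell$ in a product of harmonics of degrees $n,n'$ can be large only when the triangle with sides $n,n',\ell$ is almost degenerate. In that case $\ell$ is almost determined by $n$ and $n'$, and this creates orthogonality. We encode it as a weighted estimate on $\T^2$ and obtain Proposition \ref{Bil}. Clebsch--Gordan coefficients were used earlier in \cite{DZZ} to prove a sharp bilinear eigenfunction estimate on $\Sp^3$.

With these two estimates in hand, the nonlinear argument follows the scheme of \cite{IP1,IP2,PTW}. We give it in full.

\medskip

Two neighboring questions are not answered here. 1) We use the periodicity of the linear flow, so products of spheres of arbitrary radii are not covered. 2) On $\Sp^3\times\Sp^1$ our level set argument is borderline at every distance from the diagonal, and something more is needed.

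\medskip

On the other hand, one of the spheres can be replaced by $\T^2=(\R/2\pi\Z)^2$.

\begin{theorem}\label{Second}
Theorem \ref{Main} remains true on $\Sp^2\times\T^2$.
\end{theorem}

Section \ref{SecNot} contains the notation and the two linear estimates. The local theory is in Section \ref{SecLoc}, and profiles are studied in Section \ref{SecProf}. Theorem \ref{Main} is proved in Section \ref{SecGlob}. Section \ref{App} contains the arithmetic lemmas and the proof of Theorem \ref{Second}.

\section{Notations and preliminaries}\label{SecNot}

We write $X\lesssim Y$ for $X\le CY$, with subscripts to show the dependence of $C$, and $X\simeq Y$ for $X\lesssim Y\lesssim X$. We set $F(z)=|z|^2z$, $\T=\R/2\pi\Z$ and $\mathbb N=\{0,1,\dots\}$. We fix an even $\eta\in C_c^\infty((-2,2))$ with $0\le\eta\le1$ and $\eta=1$ on $[-1,1]$. Frequencies $N,N_j\ge1$ are dyadic.

Let $P_{\le N}=\eta(\sqrt{1-\Delta}/N)$, $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. We use freely the standard bound $O(N^4(1+Nd(x,x'))^{-10})$ for their kernels, and the Bernstein and Littlewood--Paley inequalities (see \cite{BGT1}).

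\subsection{Spherical harmonics}

Let $\mathcal E_n$ be the space of spherical harmonics of degree $n$ on $\Sp^2$. The projector onto $\mathcal E_n$ has kernel $\frac{2n+1}{4\pi}p_n(\cos\theta)$, where $\theta$ is the distance and $p_n$ the Legendre polynomial. For $n=(n_1,n_2)\in\mathbb N^2$, let $\pi_n$ be the projector of $L^2(M)$ onto $\mathcal E_{n_1}\otimes\mathcal E_{n_2}$. Then
\[
e^{it\Delta}=\sum_ne^{-it\lambda(n)}\pi_n,\qquad\lambda(n)=n_1(n_1+1)+n_2(n_2+1).
\]

Fix $N$. For $1\le D\le N/4$ we define a cutoff to the major arcs by
\begin{equation}\label{Phi}
\Phi_D(t)=\sum_{1\le q\le D}\ \sum_{a\in\Z,\ (a,q)=1}\eta\Big(\frac{qN^2}{D}\Big(\frac t{2\pi}-\frac aq\Big)\Big).
\end{equation}
The terms have disjoint supports, so $0\le\Phi_D\le1$. We set $\Phi_D=0$ if $0<D<1$, and $\Phi_D=1$ in the remaining cases. The frequency localized propagator on $\Sp^2$ has kernel
\[
K_N(t,\theta)=\frac1{4\pi}\sum_{n\ge0}\eta(n/N)(2n+1)p_n(\cos\theta)e^{-itn(n+1)}.
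\]

\begin{lemma}\label{Kernel}
If $D>0$ and $\Phi_D(t)\ne1$, then
\[
|K_N(t,\theta)|\lesssim N^2D^{-1/2}(1+N\sin\theta)^{-1/2}.
\]
\end{lemma}

\begin{proof}
The formula of Stieltjes (see \cite{Sz}) reads $p_n(\cos\theta)=\operatorname{Im}(e^{i(n+1)\theta}b_n)$, with
\[
b_n=\frac2\pi\int_0^1r^n(1-r)^{-1/2}(1-re^{2i\theta})^{-1/2}dr.
\]
Since $|1-re^{2i\theta}|\ge\sin\theta$, the differences of $(b_n)$ of order $j\le2$ are $O((1+n)^{-j-1/2}(\sin\theta)^{-1/2})$. Cut the sum defining $K_N$ into smooth dyadic pieces $1+n\simeq N'$. By Lemma \ref{Weyl}, each is $O((N'/\sin\theta)^{1/2}ND^{-1/2})$. This proves the claim when $N\sin\theta\ge1$.

For $\theta\le\pi/2$, Mehler's formula
\[
p_n(\cos\theta)=\frac1\pi\int_{-\theta}^\theta e^{i(n+1/2)s}(2\cos s-2\cos\theta)^{-1/2}ds
\]
involves a measure of bounded mass, so Lemma \ref{Weyl} gives $|K_N|\lesssim N^2D^{-1/2}$. The same holds for $\theta\ge\pi/2$, because $p_n(-x)=(-1)^np_n(x)$.
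\end{proof}

We next decompose according to the size of $\sin\theta$. For dyadic $A$, let
\[
G_A=\Big(\frac{\sin A\theta}{A\sin\theta}\Big)^2,\qquad\chi_A=G_A-G_{2A}=G_A\sin^2A\theta\quad(A<N),\qquad\chi_N=G_N.
\]
Then $\sum_{A\le N}\chi_A=1$. Each $\chi_A$ is a polynomial in $\cos\theta$ of degree at most $4A$, and $0\le\chi_A\lesssim(1+A\sin\theta)^{-2}$. Moreover $\chi_A\le(A\sin\theta)^2$ if $A<N$. Hence
\begin{equation}\label{rho}
\chi_A(\theta)(1+N\sin\theta)^{-1/2}=(A/N)^{1/2}\rho_A(\theta),\quad\text{where}\quad\sum_{A\le N}\rho_A\lesssim1.
\end{equation}
The following is the form of the non-concentration bound of \cite{PTW} that we need.

\begin{lemma}\label{NonConc}
The operator on $\Sp^2$ with kernel $\frac{2n+1}{4\pi}p_n(\cos\theta)\chi_A(\theta)$ acts on $\mathcal E_\ell$ as a scalar $m_A(n,\ell)$, and
\[
|m_A(n,\ell)|\lesssim A^{-1}\mathbf 1_{\{|n-\ell|\le4A\}}.
\]
\end{lemma}

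\begin{proof}
By the Funk--Hecke formula,
\[
m_A(n,\ell)=\frac{2n+1}2\int_0^\pi p_n(\cos\theta)p_\ell(\cos\theta)\chi_A(\theta)\sin\theta\,d\theta.
\]
This vanishes if $|n-\ell|>4A$, by orthogonality. Otherwise we use $|p_n(\cos\theta)|\lesssim(1+n\sin\theta)^{-1/2}$. If $n\ge8A$, then $\ell\simeq n$ and $|m_A|\lesssim\int\chi_A\,d\theta\lesssim A^{-1}$. If $n<8A$, then $|m_A|\lesssim A^{1/2}\int\chi_A(\sin\theta)^{1/2}d\theta\lesssim A^{-1}$.
\end{proof}

We turn to products. As a representation of $SO(3)$, the space $\mathcal E_n\otimes\mathcal E_{n'}$ is the orthogonal sum of one copy of each $\mathcal E_\ell$ with $|n-n'|\le\ell\le n+n'$. On this copy, pointwise multiplication is $c(n,n',\ell)$ times an isometry onto $\mathcal E_\ell$, where
\[
c(n,n',\ell)^2=\frac{(2n+1)(2n'+1)}{8\pi}\int_{-1}^1p_np_{n'}p_\ell .
\]
The integral vanishes unless
\begin{equation}\label{xyz}
n=y+z,\qquad n'=x+z,\qquad\ell=x+y,\qquad x,y,z\in\mathbb N.
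\end{equation}
In that case it is given by Adams' formula
\[
\frac12\int_{-1}^1p_np_{n'}p_\ell=\frac{\alpha_x\alpha_y\alpha_z}{(2(x+y+z)+1)\,\alpha_{x+y+z}},\qquad\alpha_k=4^{-k}\binom{2k}k\simeq(1+k)^{-1/2}.
\]
We refer to \cite{Ed} for these classical facts.

\begin{lemma}\label{CG}
Assume \eqref{xyz} and $n'\le N$. Let $j\simeq1+\min(x,y,z)$ and $L\simeq\min(1+\ell,N)$. Then $j\lesssim L$ and
\[
c(n,n',\ell)^2\lesssim N(jL)^{-1/2}.
\]
Moreover $|\epsilon n+\epsilon'n'-\ell|\lesssim j$, where $(\epsilon,\epsilon')$ is $(1,-1)$, $(-1,1)$ or $(1,1)$ according as the minimum is $x$, $y$ or $z$.
\end{lemma}

\begin{proof}
With $\langle k\rangle=1+k$, we have
\[
c^2\simeq\langle y+z\rangle\langle x+z\rangle\big(\langle x+y+z\rangle\langle x\rangle\langle y\rangle\langle z\rangle\big)^{-1/2}.
\]
If $x$ or $y$ is the largest of the three numbers, this is $\simeq(\langle m\rangle/j)^{1/2}$, where the middle one $m$ is at most $\max(x,z)\le N$. If $z$ is the largest, it is $\simeq\langle z\rangle(j\langle\ell\rangle)^{-1/2}$. The other assertions are immediate from \eqref{xyz}.
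\end{proof}

Taking tensor products, we find that for $n,n'\in\mathbb N^2$ and $Q\subset\mathbb N^2$,
\begin{equation}\label{Prod}
\Big\|\sum_{\ell\in Q}\pi_\ell(\pi_nf\cdot\pi_{n'}g)\Big\|_{L^2}\le\sup_{\ell\in Q}\prod_{i=1,2}c(n_i,n_i',\ell_i)\ \|\pi_nf\|_{L^2}\|\pi_{n'}g\|_{L^2}.
\end{equation}
We also see that $\int_M\prod_{j=0}^3P_{N_j}f_j=0$ unless the two largest $N_j$ are comparable.

\subsection{Linear analysis}\

\medskip

{\bf Function spaces.} Let $I$ be a compact interval with $|I|\le1$. For $u:I\to L^2$ and $v=e^{-it\Delta}u$, set
\[
\|u\|_{V^2_\Delta}^2=\sup_t\|v(t)\|_{L^2}^2+\sup_{t_0<\dots<t_m}\sum_j\|v(t_j)-v(t_{j-1})\|_{L^2}^2,\qquad\|u\|_{Y^s}^2=\sum_NN^{2s}\|P_Nu\|_{V^2_\Delta}^2.
\]
The space $Y^1(I)$ consists of the $u\in C(I:H^1)$ with finite $Y^1$ norm. For $I=[a,b]$ we put
\[
\|h\|_{\cN(I)}=\Big\|\int_a^te^{i(t-s)\Delta}h(s)ds\Big\|_{Y^1(I)}.
\]
We use the following standard facts about these norms and the atomic spaces $U^p_\Delta$, see \cite[Section 2]{HHK} and \cite{HTT,He}.
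\begin{itemize}
\item[(V1)] $\|h\|_{\cN(I)}\lesssim\sup|\int_{I\times M}h\bar v|$, over right-continuous $v$ with bounded spectrum and $\|v\|_{Y^{-1}}\le1$. In particular $\|h\|_{\cN(I)}\lesssim\|h\|_{L^1(I:H^1)}$.
\item[(V2)] An $L^4_{t,x}$ bound for free waves extends to $U^4_\Delta$, and a bilinear $L^2_{t,x}$ bound extends to $U^2_\Delta\times U^2_\Delta$. For right-continuous functions, $\|u\|_{U^4_\Delta}\lesssim\|u\|_{V^2_\Delta}$.
\item[(V3)] A linear map with norm at most $C_2$ on $U^2_\Delta$ and $C_4\ge C_2$ on $U^4_\Delta$ has norm $O(C_2(1+\log(C_4/C_2)))$ on the right-continuous elements of $V^2_\Delta$.
\end{itemize}
We also need two weaker critical norms,
\[
\|u\|_{Z(I)}^4=\sum_NN^2\|P_Nu\|_{L^4(I\times M)}^4,\qquad\|u\|_{W(I)}=\sup_NN^{-1}\|P_Nu\|_{L^\infty(I\times M)}.
\]
The Bernstein and Littlewood--Paley inequalities give
\begin{equation}\label{Emb}
\|u\|_{Z(I)}\lesssim\|u\|_{L^4(I:W^{1,8/3})},\qquad\|u\|_{W(I)}\lesssim\|u\|_{L^\infty(I:H^1)}.
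\end{equation}

\medskip

{\bf Definition of solutions.} A strong solution of \eqref{NLS} is a function which satisfies Duhamel's formula and lies in $Y^1(I)$ for every compact interval $I$ of length at most one in its domain.

\medskip

{\bf Dispersive estimates.} We begin with the level sets of a free wave.

\begin{proposition}\label{Level}
Let $\|f\|_{L^2}=1$, with $\pi_nf=0$ unless $n_1,n_2\le N$. For $H\ge N$, the set $E=\{(t,x)\in\T\times M:|e^{it\Delta}f|>H\}$ satisfies
\[
H^4|E|\lesssim N^2\big[(H/N^2)^{1/24}+(N/H)^{1/3}\big].
\]
\end{proposition}

\begin{proof}
Let $u=e^{it\Delta}f$. Since $|u|\lesssim N^2$, we may assume that $H\le N^2$ and that $N$ is large. Put $\mu=H/N^2$ and $\Lambda=C_0\mu^{-2}$, where $C_0$ is a large absolute constant. Let $g=\mathbf 1_Eu/|u|$. By Cauchy--Schwarz,
\[
H^2|E|^2\le|\langle u,g\rangle|^2\le\langle\cK g,g\rangle,
\]
where $\cK$ has kernel $K_N(t-t',\theta_1)K_N(t-t',\theta_2)$ and $\theta_i$ is the distance in the $i$-th sphere.

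For $A=(A_1,A_2)$ with $A_i\le N$ dyadic, and a function $\Phi$ on $\T$, let $\cK_A[\Phi]$ be obtained by multiplying this kernel by $\Phi(t-t')\chi_{A_1}(\theta_1)\chi_{A_2}(\theta_2)$. Thus $\cK=\sum_A\cK_A[1]$. Set $R_A=N^2/(A_1A_2)$ and $\rho_A=\rho_{A_1}(\theta_1)\rho_{A_2}(\theta_2)$. We record three bounds.

First, by Lemma \ref{Kernel} and \eqref{rho}, the kernels of $\cK_A[1-\Phi_D]$ and of $\cK_A[\Phi]$ are respectively
\begin{equation}\label{Ka}
O(N^4R_A^{-1/2}D^{-1}\rho_A)\qquad\text{and}\qquad O(N^4\|\Phi\|_{L^\infty}\rho_A).
\end{equation}

Second, $\cK_A[\Phi]$ acts on $e^{-i\tau t}\mathcal E_{\ell_1}\otimes\mathcal E_{\ell_2}$, $\tau\in\Z$, as the scalar
\[
2\pi\sum_n\widehat\Phi(\lambda(n)-\tau)\prod_{i=1,2}\eta(n_i/N)m_{A_i}(n_i,\ell_i).
\]
Lemmas \ref{NonConc} and \ref{Circle}(i) then give
\begin{equation}\label{Kb}
\|\cK_A[\Phi]\|_{L^2\to L^2}\lesssim\sup_{k\ne0}|\widehat\Phi(k)|+(A_1A_2)^{-2/3}|\widehat\Phi(0)|.
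\end{equation}

Third, for fixed $x,x'$ the kernel of $\cK_A[1]$ is $\sum_{n_i\le2N}c_ne^{-i(t-t')\lambda(n)}$, with $|c_n|\lesssim N^2\chi_{A_1}\chi_{A_2}$. By Lemma \ref{Circle}(ii) and its dual, it maps $L^{3/2}(\T)$ to $L^3(\T)$ with norm $O(N^{8/3}\chi_{A_1}\chi_{A_2})$. Since $\|\chi_{A_i}\|_{L^{3/2}(\Sp^2)}\lesssim A_i^{-4/3}$, Young's inequality in space yields
\begin{equation}\label{Kc}
\|\cK_A[1]\|_{L^{3/2}\to L^3}\lesssim R_A^{4/3}.
\end{equation}

By \eqref{Kc}, the terms with $R_A<\mu^{-1/6}$ contribute $O(\mu^{-1/3}|E|^{4/3})$ to $\langle\cK g,g\rangle$. For the other terms we put
\[
D_A=\Lambda R_A^{-1/2}\le C_0\mu^{-2+1/12}.
\]
By \eqref{Ka} and \eqref{rho}, the operators $\cK_A[1-\Phi_{D_A}]$ together contribute $O(C_0^{-1}H^2|E|^2)$. It remains to treat $\cK_A[\Phi_{D_A}]$.

\medskip

{\bf Case 1:} $\mu\le N^{-1/10}$. By \eqref{Kb} and Lemma \ref{Arcs}(i),
\[
\|\cK_A[\Phi_{D_A}]\|_{L^2\to L^2}\lesssim_\eps N^{\eps-2}D_A+(A_1A_2)^{-2/3}\min(1,D_A^2/N^2).
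\]
There are $O(\log^2N)$ values of $A$, so the first terms add up to $O(N^{-2}\mu^{-2+1/24})$. For the second terms, note that $D_A^2/N^2=C_0^2A_1A_2(N/H)^4$. Using $\min(1,r)\le r^{7/12}$, we see that they add up to $O((N/H)^{7/3})$.

\medskip

{\bf Case 2:} $\mu>N^{-1/10}$. Now $\Lambda\le N^{1/2}$, and only $O(\log^2\Lambda)$ values of $A$ have $D_A\ge1$. For these, write $\Phi_{D_A}=\Phi'+\Phi''$ as in Lemma \ref{Arcs}(ii). By \eqref{Ka}, the operators $\cK_A[\Phi'']$ together contribute $O(C_0^{-1}H^2|E|^2)$. By \eqref{Kb}, the $L^2$ norms of the operators $\cK_A[\Phi']$ add up to $O(N^{-2}\mu^{-2+1/24})$.

\medskip

We fix $C_0$ so that the terms $O(C_0^{-1}H^2|E|^2)$ can be absorbed. In both cases we obtain
\begin{equation}\label{LevelEnd}
H^2|E|^2\lesssim\mu^{-1/3}|E|^{4/3}+\big(N^{-2}\mu^{-2+1/24}+(N/H)^{7/3}\big)|E|.
\end{equation}
If the first term dominates, then $H^4|E|\lesssim N^2\mu^{1/2}$. If not, $H^4|E|\lesssim N^2(\mu^{1/24}+(N/H)^{1/3})$.
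\end{proof}

\begin{corollary}\label{Stric}
Let $|I|\le1$. Then
\begin{equation}\label{L4}
\|P_Ne^{it\Delta}f\|_{L^4(I\times M)}\lesssim N^{1/2}\|P_Nf\|_{L^2},
\end{equation}
and so $\|u\|_{Z(I)}\lesssim\|u\|_{Y^1(I)}$. Moreover, if $\|f\|_{H^1}\le B$, then
\begin{equation}\label{Refined}
\|e^{it\Delta}f\|_{Z(I)}\lesssim_B\big(\|e^{it\Delta}f\|_{W(I)}+|I|\big)^{1/100}.
\end{equation}
\end{corollary}

\begin{proof}
Let $u$ be as in Proposition \ref{Level} and $H_0=N|I|^{-3/7}$. The set where $|u|\le H_0$ contributes at most $H_0^2|I|$ to $\int_{I\times M}|u|^4$. Summing over the dyadic levels above $H_0$, we get
\[
\|u\|_{L^4(I\times M)}^4\lesssim N^2\big[|I|^{1/7}+(N^{-2}\|u\|_{L^\infty(I\times M)})^{1/24}\big].
\]
This gives \eqref{L4}. For general $f$, let $c_N=N\|P_Nf\|_{L^2}$ and $\omega=\|e^{it\Delta}f\|_{W(I)}$. By homogeneity,
\[
N^2\|P_Ne^{it\Delta}f\|_{L^4(I\times M)}^4\lesssim c_N^{4-1/25}(\omega+c_N|I|)^{1/25}.
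\]
Summing in $N$ proves \eqref{Refined}.
\end{proof}

For $N_1\ge N_2$, we write $\gamma=\gamma(N_1,N_2)=N_2/N_1+1/N_2$.

\begin{proposition}\label{Bil}
There is $\delta>0$ such that, for $N_1\ge N_2$,
\[
\|e^{it\Delta}P_{N_1}f\cdot e^{it\Delta}P_{N_2}g\|_{L^2(\T\times M)}\lesssim\gamma^\delta N_2\|P_{N_1}f\|_{L^2}\|P_{N_2}g\|_{L^2}.
\]
\end{proposition}

\begin{proof}
By \eqref{L4} we may assume $N_1\gg N_2$. Write $f,g$ for the localized functions and set $N=2N_2$, $a_n=\|\pi_nf\|_{L^2}$ and $b_{n'}=\|\pi_{n'}g\|_{L^2}$. Then $b$ is supported in $[0,N]^2$.

\medskip

{\bf Step 1: localization.} As in \cite{HTT,He}, we note that multiplication by $e^{it\Delta}g$ changes each degree by at most $N$, and the time frequency by $O(N^2)$. By almost orthogonality, we may assume that $a$ is supported in a square of side $N$ and that $\lambda(n)$ varies by at most $N^2$ on its support. One coordinate, say $n_1$, is $\simeq N_1$ on this square. Therefore
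\begin{equation}\label{Count}
\#\operatorname{supp}a\lesssim N(1+N^2/N_1)\lesssim\gamma N^2.
\end{equation}

To a triple $(n,n',\ell)$ which satisfies \eqref{xyz} in both spheres, Lemma \ref{CG} attaches signs $\epsilon_i,\epsilon_i'$ and dyadic numbers $j_i\lesssim L_i\le N$, for $i=1,2$. Since $\ell_1\ge N$, we take $L_1=N$, and we write $L=L_2$. Let $\sigma$ denote the collection of these parameters. The product to be estimated is $\sum_\sigma\Pi_\sigma$, where
\[
\Pi_\sigma=\sum_{(n,n',\ell)\text{ of type }\sigma}e^{-it(\lambda(n)+\lambda(n'))}\pi_\ell(\pi_nf\cdot\pi_{n'}g).
\]
With $X=NL/(j_1j_2)$, we claim that
\begin{equation}\label{Class}
\|\Pi_\sigma\|_{L^2(\T\times M)}\lesssim N\gamma^\delta(L/N)^{1/27}X^{7/54-1/4}\|a\|_{\ell^2}\|b\|_{\ell^2}.
\end{equation}
This is summable in $\sigma$, so it implies the proposition.

If $L<N$, then $|n_2-n_2'|\le\ell_2\lesssim L$. Cutting the ranges of $n_2$ and $n_2'$ into intervals of length $L$ and using Cauchy--Schwarz, we may thus assume in \eqref{Class} that $n_2'$ takes $O(L)$ values. We also normalize $\|a\|_{\ell^2}=\|b\|_{\ell^2}=1$.

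\medskip

{\bf Step 2: passage to the torus.} For $s\in\T^2$, define
\[
w(t,s)=\sum_na_ne^{i(n\cdot s-t\lambda(n))},\qquad w'(t,s)=\sum_{n'}b_{n'}e^{i(n'\cdot s-t\lambda(n'))}.
\]
Write $\epsilon s=(\epsilon_1s_1,\epsilon_2s_2)$, and expand
\[
w(t,\epsilon s)\,w'(t,\epsilon's)=\sum_{\tau,k}d_{\tau,k}e^{i(k\cdot s-\tau t)},\qquad d_{\tau,k}\ge0.
\]
Partition the indices $\ell$ into rectangles $Q$ of size $j_1\times j_2$. By Lemma \ref{CG}, if $\ell\in Q$, then $\epsilon n+\epsilon'n'$ lies in a fixed dilate $Q^*$ of $Q$. We use orthogonality in $\tau$ and $Q$, then the triangle inequality in $(n,n')$, then \eqref{Prod} and Lemma \ref{CG}. This gives
\[
\|\Pi_\sigma\|_{L^2}^2\lesssim\frac{N^2}{(j_1Nj_2L)^{1/2}}\sum_{\tau,Q}\Big(\sum_{k\in Q^*}d_{\tau,k}\Big)^2.
\]
Let $\psi$ be bounded and supported in $[-1,1]$, with $\widehat\psi\ge0$ everywhere and $\widehat\psi\ge1$ on a large fixed interval around $0$. A multiple of a narrow triangle function will do. Since $d_{\tau,k}\ge0$, expanding the squares shows, as in Gallagher's lemma, that
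\[
\sum_Q\Big(\sum_{k\in Q^*}d_{\tau,k}\Big)^2\lesssim j_1j_2\int_{\R^2}\psi(j_1s_1)\psi(j_2s_2)\Big|\sum_kd_{\tau,k}e^{ik\cdot s}\Big|^2ds.
\]
Let $\Omega=\{|s_1|\le1/j_1,\ |s_2|\le1/j_2\}$. We sum in $\tau$ by Plancherel and apply H\"older's inequality. Whenever $1/p+1/p_*=1/2$, we obtain
\begin{equation}\label{Transfer}
\|\Pi_\sigma\|_{L^2}\lesssim NX^{-1/4}\|w\|_{L^p(\T\times\T^2)}\|w'\|_{L^{p_*}(\T\times\Omega)}.
\end{equation}

\medskip

{\bf Step 3: estimates on the torus.} After the translation $s\mapsto s+(t,t)$, the functions $w,w'$ are free Schr\"odinger waves on $\T^2$ with spectrum in a square of side $N$. Bourgain's estimate \cite{Bo2} (see also \cite{KV}) and Galilean invariance give
\begin{equation}\label{T2}
\|w\|_{L^q(\T\times\T^2)}+\|w'\|_{L^q(\T\times\T^2)}\lesssim_qN^{1-4/q},\qquad q>4.
\end{equation}
By \eqref{Count}, $|w|\lesssim\gamma^{1/2}N$. Interpolating, we find for each $p>4$ some $\delta>0$ with
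\begin{equation}\label{wHigh}
\|w\|_{L^p(\T\times\T^2)}\lesssim\gamma^\delta N^{1-4/p}.
\end{equation}

For fixed $s$, Lemma \ref{Circle}(ii) gives $\|w'(\cdot,s)\|_{L^3(\T)}\lesssim N^{1/3}$. Applying \eqref{Squares} for each of the $O(L)$ values of $n_2'$ gives $\|w'(\cdot,s)\|_{L^{9/2}(\T)}\lesssim N^{5/9}(L/N)^{1/2}$. Hence, with $p_1=27/7$,
\[
\|w'(\cdot,s)\|_{L^{p_1}(\T)}\lesssim N^{1-2/p_1}(L/N)^{1/3}.
\]
Since $|\Omega|\simeq X/(NL)$, it follows that
\[
\|w'\|_{L^{p_1}(\T\times\Omega)}\lesssim N^{1-4/p_1}(L/N)^{2/27}X^{7/27}.
\]
Define $p_*$ by $2/p_*=7/27+10/41$, so that $2<p_*<4$ and $p>4$. Taking the geometric mean with \eqref{T2} for $q=41/10$, we get
\[
\|w'\|_{L^{p_*}(\T\times\Omega)}\lesssim N^{1-4/p_*}(L/N)^{1/27}X^{7/54}.
\]
Together with \eqref{Transfer} and \eqref{wHigh}, this proves \eqref{Class}.
\end{proof}

\section{Local well-posedness and stability theory}\label{SecLoc}

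We measure the interaction of two functions on $I\times M$ by
\[
\mathcal Q(u,v)=\sup_{N,N'}(NN')^{1/2}\|P_Nu\cdot P_{N'}v\|_{L^2(I\times M)}\le\|u\|_{Z(I)}\|v\|_{Z(I)}.
\]
A single nonlinear estimate will serve both for the local theory and for the interactions between profiles. Below, $\tilde u_j$ stands for $u_j$ or $\overline{u_j}$.

\begin{lemma}\label{Tri}
There is $\delta>0$ such that, for $|I|\le1$, $K\ge1$ and $u_1,u_2,u_3\in Y^1(I)$,
\[
\|\tilde u_1\tilde u_2\tilde u_3\|_{\cN(I)}\lesssim\big(K^{-\delta}+K|I|^{1/2}\big)\prod_{j=1}^3\|u_j\|_{Y^1}+K^3\mathcal Q(u_1,u_2)\|u_3\|_{Y^1}.
\]
In particular, $\|\tilde u_1\tilde u_2\tilde u_3\|_{\cN(I)}\lesssim\prod_j\|u_j\|_{Y^1}$.
\end{lemma}

\begin{proof}
By (V2), Proposition \ref{Bil} holds on $U^2_\Delta\times U^2_\Delta$. On $U^4_\Delta\times U^4_\Delta$, \eqref{L4} and Bernstein's inequality give the constant $\min((N_1N_2)^{1/2},N_2^2)\lesssim N_2/\gamma$. Applying (V3) in each variable and decreasing $\delta$, we get
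\begin{equation}\label{BilV}
\|P_{N_1}u\cdot P_{N_2}v\|_{L^2(I\times M)}\lesssim\gamma^\delta N_2\|P_{N_1}u\|_{V^2_\Delta}\|P_{N_2}v\|_{V^2_\Delta}.
\end{equation}

Normalize $\|u_j\|_{Y^1}=1$ and let $u_0$ be a test function as in (V1). Write $v_j=P_{N_j}u_j$, $c_0=N_0^{-1}\|v_0\|_{V^2_\Delta}$, and $c_j=N_j\|v_j\|_{V^2_\Delta}$ for $j\ge1$. Each $c_j$ is bounded in $\ell^2$ as a function of $N_j$. We must sum the integrals of $\overline{v_0}\tilde v_1\tilde v_2\tilde v_3$. Order the indices $\{a,b,c\}=\{1,2,3\}$ so that $N_a\ge N_b\ge N_c$. The integral vanishes unless $\max(N_0,N_b)\simeq N_a$.

Consider first the terms with $N_c\le\max(K,N_a/K)$. We bound them by $\|v_av_c\|_{L^2}\|v_0v_b\|_{L^2}$. Using Bernstein's inequality for $N_c\le K$, and \eqref{BilV} otherwise, we have
\[
\sum_{N_c}\|v_av_c\|_{L^2}\lesssim\big(K|I|^{1/2}+K^{-\delta}\big)N_a^{-1}c_a.
\]
By \eqref{BilV} again, $\sum_{N_b}\|v_0v_b\|_{L^2}\lesssim N_0c_0$. Since $\sum_{N_0\lesssim N_a}(N_0/N_a)c_0c_a\lesssim1$, these terms are acceptable.

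In the remaining terms, $N_1,N_2,N_3$ are within a factor $K$ of each other, and $N_0\lesssim KN_3$. We bound each of them by
\[
\|v_1v_2\|_{L^2}\|v_3\|_{L^4}\|v_0\|_{L^4}\lesssim\mathcal Q(u_1,u_2)(N_1N_2N_3)^{-1/2}N_0^{3/2}c_3c_0.
\]
The sum is $O(K^{5/2}\mathcal Q(u_1,u_2))$ by Schur's test.
\end{proof}

\begin{proposition}[Stability]\label{Stab}
For each $B$ there are $\eps_0(B)>0$ and $C(B)$ with the following property. Let $|I|\le1$ and $t_0\in I$. Suppose that $U\in Y^1(I)$ solves $(i\partial_t+\Delta)U=F(U)+e$, and that
\[
\|U\|_{L^\infty(I:H^1)}+\|U\|_{Z(I)}\le B,\qquad\|\phi-U(t_0)\|_{H^1}+\|e\|_{\cN(I)}\le\eps\le\eps_0(B).
\]
Then \eqref{NLS} has a unique solution $u\in Y^1(I)$ with $u(t_0)=\phi$, and
\[
\|U\|_{Y^1(I)}\le C(B),\qquad\|u-U\|_{Y^1(I)}\le C(B)\eps.
\]
The solution depends smoothly on $\phi$.
\end{proposition}

\begin{proof}
On any $J\subset I$, Duhamel's formula gives $\|U\|_{Y^1(J)}\le B_1+\|F(U)\|_{\cN(J)}$, with $B_1\simeq B+1$. Let $c>0$ be a small absolute constant. In Lemma \ref{Tri}, choose $K$ large and then $\kappa$ small, both depending on $B$, so that
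\[
\|\tilde U\tilde U\tilde w\|_{\cN(J)}\le c\big(B_1^{-2}\|U\|_{Y^1(J)}^2+1\big)\|w\|_{Y^1(J)}\quad\text{if}\quad|J|+\|U\|_{Z(J)}\le\kappa.
\]
We can cut $I$ into $O_B(1)$ such intervals, with $t_0$ among the endpoints.

The norm $\|U\|_{Y^1(J)}$ is continuous in the endpoints of $J$. Indeed, this holds for the $2$-variation of a continuous path when it is finite \cite[Proposition 5.8]{FV}, and we can sum in $N$ by dominated convergence. Taking $w=U$, a continuity argument gives $\|U\|_{Y^1(J)}\le2B_1$.

The difference $w=u-U$ must solve $(i\partial_t+\Delta)w=F(U+w)-F(U)-e$. On $J$, the terms linear in $w$ have norm $O(c\|w\|_{Y^1})$ in $\cN(J)$, and the quadratic and cubic terms are controlled by Lemma \ref{Tri}. So the Duhamel map is a contraction on a ball of $Y^1(J)$ whose radius depends only on $B$. Its fixed point has norm $O(\|w(t_1)\|_{H^1}+\eps)$, where $t_1$ is the starting time. The map is polynomial, so the fixed point is smooth in $w(t_1)$. We conclude by iterating over the intervals $J$.

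Finally, let $u,u'\in Y^1(I)$ be two solutions. On short enough intervals $J$, Lemma \ref{Tri} gives $\|F(u)-F(u')\|_{\cN(J)}\le c\|u-u'\|_{Y^1(J)}$. This proves uniqueness.
\end{proof}

\begin{proposition}[Local well-posedness]\label{LWP}
(i) Every $\phi\in H^1$ generates a strong solution near $t=0$. If $\|\phi\|_{H^1}$ is small, this solution exists on $[0,1]$ and $\|u\|_{Y^1([0,1])}\lesssim\|\phi\|_{H^1}$.

(ii) Strong solutions preserve $H^m$ for all integers $m\ge1$, and conserve
\[
\int_M|u|^2\qquad\text{and}\qquad\int_M\Big(\frac12|\nabla u|^2+\frac14|u|^4\Big).
\]
\end{proposition}

\begin{proof}
For (i), apply Proposition \ref{Stab} to $U=e^{it\Delta}\phi$, for which $F(U)$ is small in $\cN$ on short intervals by Lemma \ref{Tri}, and to $U=0$.

For (ii), note that $M$ is homogeneous. Hence $\phi\in H^m$ if and only if $h\mapsto\phi\circ h$ is a $C^{m-1}$ map from the isometry group to $H^1$. The flow is smooth and commutes with isometries, so $h\mapsto u\circ h$ is then $C^{m-1}$ with values in $C(I:H^1)$. Thus $u\in C(I:H^m)$. The conservation laws hold for smooth solutions, and for all solutions by stability.
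\end{proof}

\section{Profiles}\label{SecProf}

\subsection{Analysis of Euclidean profiles}

We rely on the following theorem, stated together with its standard consequences.

\begin{theorem}[\cite{RV}]\label{Euclid}
Each $v_0\in\dot H^1(\R^4)$ generates a global solution $v$ of \eqref{NLS} on $\R^4$, with
\[
\|\nabla v\|_{L^\infty_tL^2_x\cap L^4_tL^{8/3}_x}\le C(\|v_0\|_{\dot H^1}).
\]
There are $\psi^\pm\in\dot H^1$ with $v(t)-e^{it\Delta}\psi^\pm\to0$ in $\dot H^1$ as $t\to\pm\infty$, and every $\psi^-\in\dot H^1$ arises in this way. The flow is Lipschitz on bounded subsets of $\dot H^1$, uniformly in time, and preserves $H^3$.
\end{theorem}

Throughout this section, we fix intervals $I_k=[0,\tau_k]$ with $\tau_k\to0$.

\begin{definition}
A frame is a sequence $\mathcal O=(N_k,t_k,x_k)_k$ with $N_k\to\infty$, $t_k\in I_k$ and $x_k\in M$. Two frames are orthogonal if
\[
|\log(N_k/N_k')|+N_k^2|t_k-t_k'|+N_kd(x_k,x_k')\to\infty,
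\]
and equivalent if this quantity is bounded.
\end{definition}

Given a frame, choose normal coordinates $y$ centered at $x_k$. For $\psi$ on $\R^4$ and $\Psi$ on $\R\times\R^4$, set
\[
T_k\psi(y)=N_k\eta(N_k^{1/2}|y|)\psi(N_ky),\qquad\Psi_{[k]}(t)=T_k\big[\Psi(N_k^2(t-t_k))\big].
\]
The maps $T_k:\dot H^1(\R^4)\to H^1(M)$ are uniformly bounded, and $\|T_k\psi\|_{H^1}\to\|\psi\|_{\dot H^1}$. By \eqref{Emb} and scaling, if $\Psi\in L^4_tW^{1,8/3}_x$, then
\begin{equation}\label{Zscale}
\limsup_k\|\Psi_{[k]}\|_Z\lesssim\|\nabla\Psi\|_{L^4_tL^{8/3}_x}.
\end{equation}

\begin{lemma}\label{Window}
Let $S\ge1$ and $J_k=\{|t-t_k|\le SN_k^{-2}\}$. Let $v$ be a solution on $\R^4$ with $\|v(0)\|_{\dot H^1}\le B$. For large $k$, the solution $V_k$ of \eqref{NLS} with $V_k(t_k)=T_kv(0)$ exists on $J_k$, and
\[
\limsup_k\|V_k\|_{Y^1(J_k)}\le C(B),\qquad\|V_k-v_{[k]}\|_{L^\infty(J_k:H^1)}\to0.
\]
For each $\eps>0$ there is $\Psi\in C_c^\infty((-S,S)\times\R^4)$ with $\limsup_k\|V_k-\Psi_{[k]}\|_{Z(J_k)}\le\eps$. The convergence in $L^\infty(J_k:H^1)$ also holds for the linear equation.
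\end{lemma}

\begin{proof}
Let $v'$ be a solution with $v'(0)\in H^3$ and $\|v'(0)-v(0)\|_{\dot H^1}\le\eps$. On the support of $v'_{[k]}$, we have $|y|\le2N_k^{-1/2}$ and $\Delta=\Delta_{\R^4}+O(|y|^2)\partial^2+O(|y|)\partial$. Since $v'([-S,S])$ is compact in $H^3$, rescaling shows that
\[
\sup_{t\in J_k}\|(i\partial_t+\Delta)v'_{[k]}-F(v'_{[k]})\|_{H^1}=o(N_k^2).
\]
So this error tends to zero in $\cN(J_k)$. By \eqref{Zscale} and Theorem \ref{Euclid}, for large $k$ the norms of $v'_{[k]}$ in $Z$ and $L^\infty H^1$ are bounded in terms of $B$ only. Proposition \ref{Stab} gives the existence of $V_k$, its bound, and
\[
\limsup_k\|V_k-v'_{[k]}\|_{Y^1(J_k)}\lesssim_B\eps.
\]
As $\sup_t\|v-v'\|_{\dot H^1}\lesssim_B\eps$ and $\eps$ is arbitrary, the convergence follows. To find $\Psi$, approximate $v'$ in $L^4((-S,S):W^{1,8/3})$ and use \eqref{Zscale}. The linear case is the same, with Duhamel's formula in place of stability.
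\end{proof}

\begin{lemma}[Extinction]\label{Extinction}
Let $\psi\in\dot H^1(\R^4)$, $u_k=e^{i(t-t_k)\Delta}T_k\psi$ and $I_k^\pm=\{t\in I_k:\pm(t-t_k)\ge SN_k^{-2}\}$. Then
\[
\lim_{S\to\infty}\limsup_k\big(\|u_k\|_{W(I_k^\pm)}+\|u_k\|_{Z(I_k^\pm)}\big)=0.
\]
\end{lemma}

\begin{proof}
By \eqref{Refined}, it suffices to treat the $W$ norm, and by \eqref{Emb} we may take $\psi\in C_c^\infty$. Bernstein's inequality gives
\[
N^{-1}\|P_Nu_k\|_{L^\infty}\lesssim_\psi\min(N/N_k,N_k/N),
\]
so we may restrict to $K^{-1}\le N/N_k\le K$, with $K$ large and fixed. Fix $D\ge1$ and take $S\gg DK^2$. For large $k$, the times $t-t_k$ with $t\in I_k^\pm$ lie outside the support of $\Phi_D$: they avoid the arc around $0$, and they tend to $0$. Lemma \ref{Kernel}, applied at frequency $2N$ in both spheres, gives
\[
N^{-1}\|P_Nu_k\|_{L^\infty(I_k^\pm\times M)}\lesssim N^3D^{-1}\|T_k\psi\|_{L^1}\lesssim_\psi K^3/D.
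\]
Since $D$ is arbitrary, the proof is complete.
\end{proof}

\begin{proposition}\label{NLProf}
Let $\|\psi\|_{\dot H^1}\le B$, and assume that $N_k^2t_k\to s_0\in[0,\infty]$. For large $k$, the solution $U_k$ of \eqref{NLS} with $U_k(0)=e^{-it_k\Delta}T_k\psi$ exists on $I_k$, and
\begin{equation}\label{ProfBound}
\limsup_k\|U_k\|_{Y^1(I_k)}\le C(B)\|\psi\|_{\dot H^1}.
\end{equation}
For each $\eps>0$ there is $\Psi\in C_c^\infty(\R\times\R^4)$ with $\limsup_k\|U_k-\Psi_{[k]}\|_{Z(I_k)}\le\eps$.
\end{proposition}

\begin{proof}
If $s_0<\infty$, let $v$ be the Euclidean solution with $v(-s_0)=e^{-is_0\Delta}\psi$. If $s_0=\infty$, let $v$ be the one with $\psi^-=\psi$. Cut $I_k$ into $I_k^-$, $I_k\cap J_k$ and $I_k^+$. The outer intervals may be empty, and $I_k^-$ is empty for large $k$ if $s_0<S$. Write $o(1)$ for a quantity whose $\limsup$ in $k$ tends to zero as $S\to\infty$.

On $I_k\cap J_k$ we use the solution $V_k$ of Lemma \ref{Window}. On $I_k^\pm$ we use the free wave $e^{i(t-t_k)\Delta}T_k\psi^\pm$. Its $Z$ norm is $o(1)$ by Lemma \ref{Extinction}. By Lemma \ref{Tri}, it therefore solves \eqref{NLS} with an error $o(1)$ in $\cN(I_k^\pm)$. By scattering and Lemma \ref{Window}, these functions match each other at the junctions, and match $U_k(0)$ at $t=0$, up to $o(1)$ in $H^1$. Their $Y^1$ norms are bounded in terms of $B$.

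Three applications of Proposition \ref{Stab} show that $U_k$ exists on $I_k$, that it is bounded by $C(B)$ in $Y^1(I_k)$, and that
\[
\|U_k\|_{Z(I_k^\pm)}+\|U_k-V_k\|_{Z(I_k\cap J_k)}=o(1).
\]
The last assertion now follows from Lemma \ref{Window}. For small $\psi$, the linear dependence in \eqref{ProfBound} comes from Proposition \ref{LWP}(i).
\end{proof}

\subsection{Profile decomposition}

\begin{definition}
A sequence of free waves $u_k$, bounded in $H^1$, is absent from the frame $\mathcal O$ if, for every $R$,
\[
N_k\|u_k(t_k)\|_{L^2(B(x_k,R/N_k))}\to0.
\]
\end{definition}

\begin{lemma}\label{Absent}
(i) A sequence which is absent from a frame is absent from every equivalent frame.

(ii) The sequence $u_k=e^{i(t-t_k)\Delta}T_k\psi$ is absent from every frame $\mathcal O'$ orthogonal to $\mathcal O$.
\end{lemma}

\begin{proof}
(i) Let $\zeta$ be a cutoff adapted to $B(x_k,2R'/N_k)$ and equal to one on $B(x_k,R'/N_k)$. The local conservation of mass gives $|\partial_t\|\zeta u_k\|_{L^2}|\lesssim N_k/R'$. Hence
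\[
\limsup_k\sup_{|t-t_k|\le SN_k^{-2}}N_k\|\zeta u_k(t)\|_{L^2}\lesssim S/R'.
\]
It remains to let $R'\to\infty$.

(ii) We have $N\|u\|_{L^2(B(x,R/N))}\lesssim R\|u\|_{L^4}$, so we may take $\psi\in C_c^\infty$. We may also argue along subsequences. If $N_k'/N_k\to0$, we use $\|u_k\|_{L^2}\lesssim N_k^{-1}$. If $N_k'/N_k\to\infty$, we use $\|u_k\|_{L^\infty}\lesssim N_k$, which follows from $\|u_k\|_{H^m}\lesssim N_k^{m-1}$.

Suppose then that $N_k\simeq N_k'$. If $N_k^2|t_k-t_k'|\to\infty$, Lemma \ref{Extinction} gives
\[
\|u_k(t_k')\|_{L^4}\le\sum_N\big(N\|P_Nu_k\|_{L^2}\big)^{1/2}\big(N^{-1}\|P_Nu_k(t_k')\|_{L^\infty}\big)^{1/2}\to0,
\]
since the first factors have a bounded sum. In the remaining case, $N_k^2|t_k-t_k'|$ is bounded and $N_kd(x_k,x_k')\to\infty$. By the support of $T_k\psi$, the sequence $u_k$ is absent from $(N_k,t_k,x_k')_k$, which is equivalent to $\mathcal O'$.
\end{proof}

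The next statement is a finite version of the decomposition of Keraani \cite{Ker}.

\begin{proposition}\label{PD}
Let $\|\phi_k\|_{H^1}\le B$ and $\eps>0$. After passing to a subsequence, there are finitely many pairwise orthogonal frames $\mathcal O^\alpha$ and functions $\psi^\alpha\in\dot H^1(\R^4)$ such that
\[
\phi_k=\sum_\alpha e^{-it_k^\alpha\Delta}T_k^\alpha\psi^\alpha+r_k,
\]
where
\[
\sum_\alpha\|\psi^\alpha\|_{\dot H^1}^2+\limsup_k\|r_k\|_{H^1}^2\le B^2,\qquad\limsup_k\|e^{it\Delta}r_k\|_{Z(I_k)}\le\eps.
\]
\end{proposition}

\begin{proof}
We start from $r_k=\phi_k$. Suppose that some profiles have been extracted, that the first inequality holds, and that $u_k=e^{it\Delta}r_k$ is absent from their frames. If the second inequality holds, we stop.

Otherwise, note that $\|P_{\le K}u_k\|_{Z(I_k)}\to0$ for each $K$, because $\tau_k\to0$. Applying \eqref{Refined} to $u_k-P_{\le K}u_k$, we find along a subsequence a frame $\mathcal O$ with
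\[
N_k^{-1}|P_{N_k}u_k(t_k,x_k)|\ge c(B,\eps)>0.
\]
The part of the kernel of $P_{N_k}$ outside $B(x_k,R/N_k)$ has norm $O(N_k/R)$ in $L^{4/3}$, and $u_k(t_k)$ is bounded in $L^4$. So for some $R=R(B,\eps)$,
\begin{equation}\label{Mass}
N_k\|u_k(t_k)\|_{L^2(B(x_k,R/N_k))}\ge c'(B,\eps)>0.
\end{equation}
By Lemma \ref{Absent}(i), we may pass to a subsequence along which $\mathcal O$ is orthogonal to the previous frames.

Along a further subsequence, $N_k^{-1}u_k(t_k,y/N_k)$ converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to some $\psi\in\dot H^1(\R^4)$. By \eqref{Mass}, $\|\psi\|_{\dot H^1}\ge c''(B,\eps)>0$. Let $r_k'=r_k-e^{-it_k\Delta}T_k\psi$. Weak convergence gives
\[
\|r_k'\|_{H^1}^2=\|r_k\|_{H^1}^2-\|\psi\|_{\dot H^1}^2+o(1).
\]
The sequence $e^{it\Delta}r_k'$ is absent from $\mathcal O$ by strong convergence, and from the previous frames by Lemma \ref{Absent}(ii). We repeat the argument with $r_k'$. The process stops after at most $(B/c'')^2$ steps.
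\end{proof}

\section{Global existence}\label{SecGlob}

The $H^1$ norm is controlled by the conserved quantities, and the equation is invariant under $u(t)\mapsto\overline{u(-t)}$. In view of Propositions \ref{Stab} and \ref{LWP}, Theorem \ref{Main} is therefore a consequence of the following statement.

\begin{theorem}\label{Uniform}
For each $B$ there are $\tau>0$ and $C$ such that every solution with $\|u(0)\|_{H^1}\le B$ exists on $[0,\tau]$ and satisfies $\|u\|_{Y^1([0,\tau])}\le C$.
\end{theorem}

\begin{proof}
If not, there are data $\phi_k$ with $\|\phi_k\|_{H^1}\le B$ which have no solution of norm at most $k$ in $Y^1(I_k)$, where $I_k=[0,1/k]$. Apply Proposition \ref{PD} with an $\eps$ to be chosen. We may assume that each sequence $(N_k^\alpha)^2t_k^\alpha$ has a limit in $[0,\infty]$. Let $U_k^\alpha$ be the solutions given by Proposition \ref{NLProf}, and set
\[
U_k=\sum_\alpha U_k^\alpha,\qquad R_k=e^{it\Delta}r_k.
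\]
Then $(U_k+R_k)(0)=\phi_k$. By Duhamel's formula, Lemma \ref{Tri} and \eqref{ProfBound},
\[
\limsup_k\|U_k+R_k\|_{Y^1(I_k)}\lesssim B+C(B)^3\sum_\alpha\|\psi^\alpha\|_{\dot H^1}^3\lesssim_B1.
\]
Hence, for large $k$, both $U_k$ and $R_k$ are bounded in $Y^1(I_k)$ by a constant which does not depend on $\eps$.

The function $U_k+R_k$ solves \eqref{NLS} with the error
\[
e_k=\Big[\sum_\alpha F(U_k^\alpha)-F(U_k)\Big]+\big[F(U_k)-F(U_k+R_k)\big].
\]
The first bracket is a finite sum of products, each of which contains two different profiles. By Lemma \ref{Tri} and Lemma \ref{Orth} below, it tends to zero in $\cN(I_k)$. Each term in the second bracket contains a factor $R_k$ or $\overline{R_k}$. Since $\mathcal Q(R_k,\cdot)\le\|R_k\|_Z\|\cdot\|_Z$, Lemma \ref{Tri} gives
\[
\limsup_k\|e_k\|_{\cN(I_k)}\lesssim_BK^{-\delta}+K^3\eps.
\]
Choose $K$ large and then $\eps$ small, depending only on $B$. For large $k$, Proposition \ref{Stab} provides a solution with data $\phi_k$ and norm $O_B(1)$ in $Y^1(I_k)$. This is a contradiction.
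\end{proof}

It remains to show that different profiles do not interact.

\begin{lemma}\label{Orth}
If $\alpha\ne\beta$, then $\mathcal Q(U_k^\alpha,U_k^\beta)\to0$.
\end{lemma}

\begin{proof}
The quantity $\mathcal Q$ is subadditive in each argument and bounded by the product of the $Z$ norms. By Proposition \ref{NLProf}, we may thus replace each profile by $\Psi_{[k]}$, with $\Psi\in C_c^\infty$, in the corresponding frame. We have
\[
N^{1/2}\|P_N\Psi_{[k]}\|_{L^4_{t,x}}\lesssim_\Psi\min(N/N_k,N_k/N)^{1/2}.
\]
So, up to an arbitrarily small error, only the frequencies with $K^{-1}\le N/N_k\le K$ matter. For these, the kernel bound gives
\[
N^{1/2}|P_N\Psi_{[k]}|\lesssim_{K,\Psi}N_k^{3/2}(1+N_kd(x,x_k))^{-10}\mathbf 1_{\{N_k^2|t-t_k|\le C_\Psi\}}.
\]
The right-hand side is a bump function, normalized in $L^4_{t,x}$ and adapted to the frame. For two orthogonal frames, the product of the two bumps tends to zero in $L^2_{t,x}$.
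\end{proof}

\section{Appendix}\label{App}

\subsection{Weyl sums and major arcs}

We use two estimates of Bourgain. The first \cite{Bo1} (see also \cite[Lemma 3.1]{He}) is
\begin{equation}\label{Squares}
\Big\|\sum_{0\le n\le N}a_ne^{-itn(n+1)}\Big\|_{L^p(\T)}\lesssim_pN^{1/2-2/p}\|a\|_{\ell^2},\qquad p>4.
\end{equation}
It is usually stated with $n^2$, and $n(n+1)=((2n+1)^2-1)/4$ reduces it to that form. The second is the Weyl bound \cite[Lemma 3.18]{Bo2}. If $t/2\pi=a/q+\beta$ with $(a,q)=1$, $q\le N'$ and $|\beta|\le1/(qN')$, then
\begin{equation}\label{WeylB}
\sup_s\Big|\sum_{n\in\Z}\eta(n/N')e^{i(ns-tn^2)}\Big|\lesssim\frac{N'}{\sqrt{q(1+N'^2|\beta|)}}.
\end{equation}

\begin{lemma}\label{Weyl}
Let $(c_n)$ be supported in $|n|\le N'$, with $N'\lesssim N$, and let its differences of order $j\le2$ be $O(N'^{-j})$. If $\Phi_D(t)\ne1$, then
\[
\sup_s\Big|\sum_nc_ne^{i(ns-tn(n+1))}\Big|\lesssim ND^{-1/2}.
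\]
\end{lemma}

\begin{proof}
We may assume $D\ge1$. We have $c_n=\eta(n/N')\int_\T h(s)e^{ins}ds$, where $|h(s)|\lesssim N'(1+N'|s|)^{-2}$ for $|s|\le\pi$. So \eqref{WeylB} applies, with $a/q$ given by Dirichlet's lemma. Its right-hand side increases with $N'$. Finally, $\Phi_D(t)\ne1$ forces $q(1+N^2|\beta|)>D$.
\end{proof}

The next lemma is a form of the major arc argument of \cite{Bo1}.

\begin{lemma}\label{Arcs}
Let $1\le D\le N/4$ and $\eps>0$.

(i) We have $|\widehat\Phi_D(0)|\lesssim D^2N^{-2}$, and $|\widehat\Phi_D(k)|\lesssim_\eps DN^{\eps-2}$ for $k\ne0$.

(ii) If $D\le\Lambda\le N^{1/2}$, then $\Phi_D=\Phi'+\Phi''$, with
\[
\sup_k|\widehat{\Phi'}(k)|\lesssim_\eps\Lambda^\eps DN^{-2},\qquad\|\Phi''\|_{L^\infty}\lesssim_\eps\Lambda^{-2}.
\]
\end{lemma}

\begin{proof}
The sum over $a$ in \eqref{Phi} produces a Ramanujan sum, which is bounded by $\gcd(q,k)$. Hence
\[
|\widehat\Phi_D(k)|\lesssim\frac D{N^2}\Big(1+\frac{|k|}{N^2}\Big)^{-2}\sum_{q\le D}\frac{\gcd(q,k)}q.
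\]
The last sum is at most $D$. It is also $O(d(k,D)\log2D)$, where $d(k,D)$ is the number of divisors of $k$ up to $D$. So (i) follows from the divisor bound.

For (ii), let $\Phi''$ be the part of the Fourier series where $k=0$ or $d(k,D)>\Lambda^{\eps/2}$. The bound on $\Phi'$ is then clear. For any integer $m\ge1$,
\[
\sum_{0<|k|\le X}d(k,D)^m\le\sum_{e_1,\dots,e_m\le D}\frac{2X}{\operatorname{lcm}(e_1,\dots,e_m)}\le2X\sum_{r\le D^m}\frac{d(r,D)^m}r\lesssim_mXD.
\]
So $\Phi''$ has $O_m(X\Lambda^{1-\eps m/2})$ frequencies with $0<|k|\le X$. Summing the coefficients, we get $\|\Phi''\|_{L^\infty}\lesssim_mD^2N^{-2}+\Lambda^{3-\eps m/2}$. We take $m\ge10/\eps$.
\end{proof}

\begin{lemma}\label{Circle}
(i) A rectangle with sides parallel to the axes, of lengths $\simeq A_1$ and $\simeq A_2$ with $A_i\ge1$, contains $O((A_1A_2)^{1/3})$ points $n\in\mathbb N^2$ with a given value of $\lambda(n)$.

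(ii) If $w(t)=\sum_{0\le n_1,n_2\le N}a_ne^{-it\lambda(n)}$, then $\|w\|_{L^3(\T)}\lesssim N^{1/3}\|a\|_{\ell^2}$.
\end{lemma}

\begin{proof}
(i) This is Jarn\'ik's argument. The points lie on a strictly decreasing and strictly concave arc. If there are $m+1$ of them, the $m$ consecutive differences are distinct integer vectors with nonzero coordinates. At least half of these vectors have coordinates $O(A_1/m)$ and $O(A_2/m)$. Hence $m\lesssim A_1A_2/m^2$.

(ii) Let $\|a\|_{\ell^2}=1$, with $N$ large, and let $E=\{|w|>\mu N\}$, where $0<\mu\lesssim1$. It suffices to show that $|E|\lesssim N^{-2}\mu^{-5/2}$. The equation $\lambda(n)=\tau$ reads $(2n_1+1)^2+(2n_2+1)^2=4\tau+2$, and it has $O_\eps(N^\eps)$ solutions. Thus $\|w\|_{L^2}^2\lesssim_\eps N^\eps$, which settles the case $\mu\le N^{-1/10}$.

Otherwise, let $\Lambda=C_0\mu^{-2}\le N^{1/2}$ and $k(t)=(\sum_{n\in\Z}\eta(n/N)e^{-itn(n+1)})^2$. By Lemma \ref{Weyl},
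\[
N^{-2}|k|\lesssim\Lambda^{-1}+\sum_{D\le\Lambda\text{ dyadic}}D^{-1}\Phi_D.
\]
By Cauchy--Schwarz and Lemma \ref{Arcs}(ii),
\[
\mu^2|E|^2\lesssim N^{-2}\langle|k|*\mathbf 1_E,\mathbf 1_E\rangle\lesssim\Lambda^{-1}|E|^2+\Lambda^{1/4}N^{-2}|E|.
\]
The first term is absorbed when $C_0$ is large.
\end{proof}

\subsection{The case of $\Sp^2\times\T^2$}

We now prove Theorem \ref{Second}. The spectral parameter is $n=(n_1,\xi)\in\mathbb N\times\Z^2$, with $\lambda(n)=n_1(n_1+1)+|\xi|^2$. The kernel of the propagator, localized to $n_1,|\xi_1|,|\xi_2|\lesssim N$, is $K_N(t,\theta)$ times two Weyl sums. By Lemmas \ref{Kernel} and \ref{Weyl}, if $\Phi_D(t)\ne1$ it is
\begin{equation}\label{KerT}
O\big(N^4D^{-3/2}(1+N\sin\theta)^{-1/2}\big).
\end{equation}
This is what the proof of Lemma \ref{Extinction} needs. The rest of Sections \ref{SecLoc}--\ref{SecGlob} uses only Propositions \ref{Level} and \ref{Bil}, the homogeneity of the manifold, and the remark following \eqref{Prod}. The last two remain true, so it suffices to prove the two propositions.

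\medskip

{\bf Level sets.} We decompose with a single cutoff $\chi_A(\theta)$. We put $R_A=N/A$ and $D_A=(\Lambda R_A^{-1/2})^{2/3}$ for every $A$, so that \eqref{Kc} is not used. By \eqref{KerT} and \eqref{rho}, the kernel of $\cK_A[1-\Phi_{D_A}]$ is again $O(N^4\Lambda^{-1}\rho_A)$.

The operator $\cK_A[\Phi]$ preserves $\xi$, and for fixed $\xi$ the equation $\lambda(n)=\tau$ has at most one solution. So \eqref{Kb} holds with $A^{-1}$ in place of $(A_1A_2)^{-2/3}$. Finally,
\[
\sum_AD_A\lesssim\mu^{-4/3},\qquad\sum_AA^{-1}D_A^2/N^2\lesssim\sum_AA^{-1/3}(N/H)^{8/3}\lesssim(N/H)^{7/3}.
\]
With these bounds, Cases 1 and 2 lead to \eqref{LevelEnd} as before.

\medskip

{\bf The bilinear estimate.} Step 1 reduces matters to a cube of side $N$, with $\#\operatorname{supp}a\lesssim\gamma N^3$, since one of the three coordinates has size $\simeq N_1$. There is now a single sphere, and so a single pair $j\lesssim L\le N$. As before, we may assume that $n_1'$ takes $O(L)$ values, so that $\#\operatorname{supp}b\lesssim LN^2$. In Step 2, we take boxes $Q$ of size $j\times1\times1$, with signs $+$ in the last two variables. This gives
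\[
\|\Pi_\sigma\|_{L^2}\lesssim N^{1/2}(j/L)^{1/4}\|w\|_{L^4(\T\times\T^3)}\|w'\|_{L^4(\T\times\T^3)}.
\]
On $\T^3$, a free wave with unit mass and spectrum in a cube of side $N$ has $L^p_{t,x}$ norm $O(N^{3/2-5/p})$ for all $p>10/3$, by \cite{BD,KV}. Interpolating with the trivial bound in $L^\infty$, we find $\delta>0$ such that
\[
\|w\|_{L^4}\lesssim N^{1/4}\gamma^\delta,\qquad\|w'\|_{L^4}\lesssim N^{1/4}(L/N)^\delta.
\]
Therefore $\|\Pi_\sigma\|_{L^2}\lesssim N\gamma^\delta(j/L)^{1/4}(L/N)^\delta$, which is summable in $j$ and $L$. This completes the proof of Theorem \ref{Second}.

\end{document}
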